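\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bc}{{\mathbb C}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bh}{{\mathbb H}}

\begin{document}
\title[Cusp shapes of hyperbolic knots]{Symplectic quandles and the density of cusp shapes of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cusp shapes of hyperbolic knots in $S^3$ are dense in the moduli space of Euclidean tori. More precisely, every $\tau\in\bc$ with $\im\tau\geq 4/5$ is a limit of longitude-to-meridian ratios of hyperbolic knots. We construct an explicit Kleinian group in which the shape of one cusp is a free parameter. We then convert this group into knot groups with an arbitrarily small change of that shape. As further applications, we approximate all the cusp shapes of a link at once, and we prove density for knots in any closed orientable 3-manifold.
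\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The boundary torus of a hyperbolic knot exterior carries a Euclidean structure, well defined up to scale, which is called the cusp shape. It controls the first-order behavior of long Dehn surgeries, and its real part is related to the signature of the knot \cite{DJLT}. Since there are only countably many knots, the natural realization problem asks which Euclidean tori are limits of cusp shapes.

For general hyperbolic 3-manifolds the problem was solved by Nimershiem, who used circle packings to show that every torus is such a limit \cite{Ni}. Dang and Purcell proved the same for manifolds of tunnel number one \cite{DP}. Knots in $S^3$ are much more constrained, because the meridian has length at most $6$ \cite{Ag,La}. The shapes of highly twisted knots were estimated by Purcell \cite{Pu1}, and those of alternating knots become long and thin as the twist number grows \cite{LP}. Individual limits are also known, such as the square torus \cite{Pu2}. To our knowledge it has remained open whether the cusp shapes of knots are dense. The constructions of knots with prescribed geometric limits by Purcell and Souto \cite{PS} and by Fuchs, Purcell and Stewart \cite{FPS} do not decide this, since there the knot lies far from the region whose geometry is prescribed.

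We show that the cusp shapes of knots are dense. In fact we keep track of the meridian and the Seifert longitude, and prove that their ratios accumulate at every point of the half-plane $\im\tau\geq 4/5$. This half-plane contains a fundamental domain of the modular group. Some positive lower bound on $\im\tau$ is necessary, although we do not claim that $4/5$ is the best one. (See Section 5.)

We write parabolic elements in the notation of Jo and Kim \cite{JK}, which builds on the coloring vectors of Inoue and Kabaya \cite{IK}. They replace a parabolic matrix by a vector in $\bc^2$, so that conjugation becomes the symplectic quandle operation and traces are read from determinants. They use it to compute the cusp shapes of a given 2-bridge knot. In this notation, the elements of a cusp group are given by the multiples of a single vector, and one condition on a determinant makes the product of two parabolic elements parabolic again. We take such a product as the meridian, and obtain a longitude of any desired ratio by rescaling its vector. This gives a manifold $N_\tau$ of infinite volume with a cusp of shape exactly $\tau$. It has a further parabolic curve $\beta$ on its boundary, which bounds a disc once the meridian is killed and the remaining tori are filled along suitable long slopes. (See Sections 3 and 4.)

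The remaining task is to close up the end of $N_\tau$ inside $S^3$. We first pack its conformal boundary by circles and double, following Brooks \cite{Br1,Br2} as in \cite{HP,FPS}. We then glue on pieces supplied by a theorem of Myers \cite{My}, and remove the resulting cusps in pairs by opposite twists, an idea taken from \cite{PS}. Such pieces must have some 1-manifold drilled out of them, and it cannot be a new link component. We use the handle dual to the disc bounded by $\beta$. The knot runs through this handle, but knotting the handle changes only the cusp of $\beta$ and leaves the cusp of the knot untouched.

Section 2 collects the results that we quote. The manifold $N_\tau$ is built in Section 3 and turned into a knot in a handlebody in Section 4. Section 5 contains the density theorems. The appendix proves the version of Brooks' theorem that we need.

\section{Preliminaries}
All 3-manifolds are oriented, and $N(\cdot)$ denotes an open regular neighborhood.

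\subsection{Cusp shapes}
Let $\mu,\lambda$ generate the group of a rank two cusp. After conjugation they act as $z\mapsto z+1$ and $z\mapsto z+\tau$, and we orient $\lambda$ so that $\im\tau>0$. We call $\tau$ the \emph{shape} of $(\mu,\lambda)$. For a hyperbolic knot $K\subset S^3$, the \emph{cusp shape} $\tau(K)$ is the shape of the meridian and the Seifert longitude. The moduli space of Euclidean tori up to similarity is the quotient $\mathcal M$ of the upper half-plane by $PSL(2,\bz)$.

If $G$ is a torsion-free geometrically finite Kleinian group with domain of discontinuity $\Omega$, the \emph{core} of $\bh^3/G$ is the compact manifold obtained from $(\bh^3\cup\Omega)/G$ by deleting standard cusp neighborhoods. A rank two cusp leaves a torus in its boundary, and a rank one cusp leaves an annulus.

\subsection{Hyperbolic pairs}
\begin{definition}
Let $M$ be a compact 3-manifold and $P$ a pants decomposition of its boundary components other than tori. The pair $(M,P)$ is \emph{hyperbolic} if the complement in $M$ of $P$ and of the boundary tori has a complete hyperbolic metric of finite volume with totally geodesic boundary.
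\end{definition}

We use the following results.
\begin{enumerate}
\item[(H1)] (Thurston; see \cite{Ka}.) If $M$ is irreducible and $\partial$-irreducible, has no essential annulus or torus, and has a boundary component of genus at least two, then $(M,P)$ is hyperbolic for every $P$.
\item[(H2)] (Myers \cite{My}.) Let $M$ be compact and connected with no sphere in its boundary. Every non-empty compact proper 1-submanifold of $M$ is homotopic, relative to its boundary, to one whose exterior is irreducible and $\partial$-irreducible and has no essential annulus or torus.
\item[(H3)] (See \cite{Ad}.) Every homeomorphism between complete finite area hyperbolic thrice-punctured spheres is isotopic to an isometry. Hence gluing hyperbolic pairs along all their boundary pants gives a complete hyperbolic manifold of finite volume, in which the pieces embed isometrically.
\item[(H4)] (Thurston \cite{Th}.) Fill some of the tori of a hyperbolic pair along slopes which tend to infinity. The filled pairs are eventually hyperbolic, and the shapes of the unfilled tori converge to their original values.
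\end{enumerate}
When $P\neq\emptyset$, (H4) follows from the usual statement by doubling along the geodesic boundary and applying Mostow--Prasad rigidity.

\subsection{Handlebodies and twists}\label{twists}
A simple closed curve on the boundary of a handlebody is \emph{primitive} if it represents a member of a free basis of the fundamental group. Such a curve meets some meridian disc exactly once (see \cite{Go}). Therefore attaching a 2-handle along it gives a handlebody. Also, if two handlebodies are glued along an annulus which is primitive in one of them, the result is a handlebody.

Let $F$ be a disc or an annulus embedded in a 3-manifold, and give $\partial F$ the framing induced by $F$. An \emph{$n$-twist along $F$} is the $1/n$-surgery on $\partial F$ if $F$ is a disc, and the $(1/n,-1/n)$-surgery on $\partial F$ if $F$ is an annulus. The surgered manifold is homeomorphic to the original one, by a map which is the identity outside $N(F)$.

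\subsection{Circle packings}
Let $G$ be as in Section 2.1, and put $S=\Omega/G$. A \emph{configuration} is a $G$-invariant family of closed round discs in $\Omega$ with disjoint interiors, finite modulo $G$. The components of the complement of its image in $S$ are its \emph{interstices}. Suppose that a puncture of $S$ corresponds to $z\mapsto z+1$ and to an upper half-plane. A row of tangent discs of diameter $1$ placed high in that half-plane cuts off an interstice, which we call a \emph{punctured monogon}. A configuration is \emph{complete} if each interstice is a triangle or a punctured monogon.

\begin{proposition}[Brooks]\label{brooks}
Suppose that $S$ has a puncture. For every $\epsilon>0$, some $(1+\epsilon)$-quasiconformal conjugate of $G$ has a complete configuration.
\end{proposition}

This is a form of the main construction of \cite{Br2}. Since we need this particular behavior at the punctures, a proof is given in Appendix \ref{app}.

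\section{Symplectic quandle and a cusp of prescribed shape}

\subsection{Parabolic elements as vectors}
Let $\langle v,w\rangle=\det(v,w)$ on $\bc^2$. For $v\neq0$ and $t\in\bc$, define $T_v^t\in SL(2,\bc)$ by
$$T_v^t(w)=w+t\langle v,w\rangle v.$$
Then $T_v^1$ is the parabolic element attached to $\pm v$ in \cite{IK,JK}, and $T_v^{-1}(w)=w+\langle w,v\rangle v$ is the symplectic quandle operation $w\rhd v$. The element $T_v^t$ is attached to $\sqrt t\,v$. If $\langle v,w\rangle=1$, then
\begin{equation}\label{translation}
T_v^t(\xi v+w)=(\xi+t)v+w .
\end{equation}
Let $a,b$ be the standard basis, and identify the line through $za+b$ with $z\in\bc$.

\begin{lemma}\label{vectors}
We have $\tr(T_a^sT_b^t)=2-st$ and $T_a^2T_b^2=-T_{a+b}^{-2}$. In the coordinate $\zeta=\frac{1}{2(z-1)}$, the element $T_{a+b}^{-2t}$ acts as $\zeta\mapsto\zeta+t$.
\end{lemma}
\begin{proof}
The first two statements follow from
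$$T_a^sT_b^t=\begin{pmatrix}1-st&s\\-t&1\end{pmatrix},\qquad T_{a+b}^{-2}=\begin{pmatrix}3&-2\\2&-1\end{pmatrix}.$$
The vector $\xi(a+b)+b$ has $z=\xi/(\xi+1)$, so $\zeta=-(\xi+1)/2$. Now apply (\ref{translation}).
\end{proof}

From now on we work in $PSL(2,\bc)$, and put
$$x_1=T_a^2,\quad y_1=T_a^{5i/2},\quad x_2=T_b^2,\quad y_2=T_b^{-5i/2},\qquad \mu=x_1x_2,\quad \gamma=y_1y_2 .$$
By Lemma \ref{vectors}, $\mu$ is the translation $\zeta\mapsto\zeta+1$, and $\gamma$ is hyperbolic with trace $\pm17/4$.

\subsection{The manifold $N_0$}
Let $\iota(z)=1/\bar z$. Consider the following ten round discs in the Riemann sphere:
\begin{equation}\label{discs}
\begin{gathered}
\pm\re z\geq1,\qquad \pm\im z\geq\tfrac54,\qquad |z\mp\tfrac12|\leq\tfrac12,\qquad |z\mp\tfrac{2i}5|\leq\tfrac25,\\
C^{\pm}:\ |z\mp\tfrac{5i}4|\leq\tfrac34 .
\end{gathered}
\end{equation}
The inversion $\iota$ exchanges the four half-planes with the next four discs. It preserves $C^\pm$, because $(5/4)^2=1+(3/4)^2$. Let $\mathcal P\subset\bh^3$ be the complement of the ten open half-spaces spanned by these discs.

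\begin{lemma}\label{block}
The elements $x_1,y_1,x_2,y_2$ pair the first eight faces of $\mathcal P$. The quotient $N$ is a complete hyperbolic manifold whose boundary is a totally geodesic open annulus with core curve $\gamma$. It has two rank two cusps and one rank one cusp, generated by $\mu$. The core of $N$ is a boundary connected sum of two copies of $T^2\times I$, and
$$\pi_1(N)=\langle x_1,y_1\rangle*\langle x_2,y_2\rangle\cong\bz^2*\bz^2 .$$
\end{lemma}
\begin{proof}
The elements $x_1,y_1$ translate $z$ by $2$ and $5i/2$, and $x_2,y_2$ translate $1/z$ by $-2$ and $-5i/2$. So they pair the faces, and each group of four faces has one cycle of four right-angled edges. The four half-planes meet the next four discs only at the tangency points $\pm1$. These form one cycle, whose cycle transformation $\mu$ is parabolic.

The circle $\partial C^+$ is orthogonal to the line $\im z=5/4$, and $C^+$ is disjoint from the other three half-planes and from $C^-$. Applying $\iota$, we see that $\partial C^+$ is orthogonal to $|z-2i/5|=2/5$ and that $C^+$ misses the remaining three discs. The same holds symmetrically for $C^-$. Since $y_1(C^-)=C^+$ and $y_2(C^+)=C^-$, the last two faces join to form a totally geodesic annulus with holonomy $\gamma$. Completeness now follows as in Poincar\'e's polyhedron theorem \cite{Ma}.

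Cut the core along the unit hemisphere, which meets it in a disc. The upper part lies between a horizontal torus and the graph of a continuous function on $\bc/\langle x_1,y_1\rangle$, so it is $T^2\times I$. The lower part is its image under $\iota$.
\end{proof}

Let $N_0=N\cup N^*$ be the double of $N$ along its boundary annulus. It is complete and geometrically finite. We mark the elements coming from the second copy by a star, and put
$$\beta=\mu^*=x_1^*x_2^* .$$
Thus $\gamma=y_1y_2=y_1^*y_2^*$. The manifold $N_0$ has four rank two cusps, and two rank one cusps generated by $\mu$ and $\beta$. Besides the tori, its core has a single boundary component, of genus three.

\subsection{Key lemma}
For $R>0$, let $U_R^\pm\subset\bh^3$ be the closed half-space spanned by $\{\pm\im\zeta\geq R\}$. It is invariant under $\mu$.

\begin{lemma}\label{key}
If $R>2/5$, then $U_R^+/\langle\mu\rangle$ and $U_R^-/\langle\mu\rangle$ embed disjointly in $N_0$.
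\end{lemma}
\begin{proof}
Put $r=1/(4R)<5/8$. The half-space $U_R^-$ is spanned by the disc $B$ with center $1+ir$ and radius $r$. Let $E$ be the part of $U_R^-$ between the planes spanned by $\re\zeta=0$ and $\re\zeta=-1/2$, that is, by $\re z=1$ and $|z-1/2|=1/2$. The part between $\re\zeta=0$ and $\re\zeta=1/2$ is carried by $x_1^{-1}$ to the mirror image of $E$ in the imaginary axis. So the two quotients are assembled from $E$ and its three images under the reflections in the coordinate axes. These reflections preserve $\mathcal P$.

Let $\sigma$ be the reflection in $\partial C^+$, so that $\sigma(\mathcal P)$ is a copy of $\mathcal P$ belonging to $N^*$. It suffices to prove two statements. First, $E$ lies in $\mathcal P\cup\sigma(\mathcal P)$ and meets no face other than their common face and the two faces of $\mathcal P$ through $1$. Second, $E$ and $\sigma(E)$ lie over the open first quadrant. Indeed, the four pieces are then disjoint in each copy of $\mathcal P$, and the only identifications among them are those made by $x_1$ and $x_2$.

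The set $B\setminus\{1\}$ lies in the interior of the disc $B_0$ with center $1+5i/8$ and radius $5/8$. Hence
$$B\setminus\{1\}\subset\{\re z>0,\ 0<\im z<\tfrac54\}.$$
The power of the point $5i/4$ with respect to $\partial B_0$ is $1$. So $\sigma(B_0)$ is the image of $B_0$ under the homothety with center $5i/4$ and ratio $9/16$. It has center $\frac{72+115i}{128}$ and radius $\frac{45}{128}$. Since $\sigma(1)=\frac{9+40i}{41}$, we get
$$\sigma(B)\subset\{0<\re z<1,\ 0<\im z<\tfrac54\}.$$
This proves the second statement.

Both $\partial B$ and $\partial C^+$ are orthogonal to the unit circle, so $B$ and $\sigma(B)$ are invariant under $\iota$. By the two inclusions, $\sigma(B)$ therefore misses every disc of (\ref{discs}) except $C^+$, and $B$ misses every disc except $C^+$ and the two discs through $1$. Disjoint discs span disjoint half-spaces, and the first statement follows.
\end{proof}

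Let $\im\tau>4/5$, and put
$$R=\tfrac12\im\tau,\qquad \lambda=T_{a+b}^{-2\tau}.$$
By Lemma \ref{vectors}, $\lambda$ is the translation $\zeta\mapsto\zeta+\tau$. It commutes with $\mu$ and carries $\partial U_R^-$ to $\partial U_R^+$. Remove from $N_0$ the interiors of the two sets in Lemma \ref{key}, and identify the two new boundary components by $\lambda$. We denote the result by $N_\tau$. This is an instance of Maskit's second combination theorem \cite{Ma}.

\begin{proposition}\label{seed}
The manifold $N_\tau$ is complete and geometrically finite. Its cusps are the four rank two cusps of $N_0$, the rank one cusp $\beta$, and a rank two cusp on which $(\mu,\lambda)$ has shape $\tau$. Its core is obtained from that of $N_0$ by attaching $T^2\times I$ along the annulus of $\mu$. The class of $\beta$ in $H_1(N_\tau)$ is non-zero.
\end{proposition}
\begin{proof}
The gluing is an isometry between totally geodesic boundary components, and it preserves each horosphere centered at $\zeta=\infty$. So the remaining part $|\im\zeta|\leq R$ of the rank one cusp closes up to a complete cusp with cross-section $\bc/(\bz+\tau\bz)$. Outside the cusp neighborhoods, the manifold together with its conformal boundary is still compact. This gives the first two statements.

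In the core, a neighborhood of the curve $\mu$ on the boundary is divided into three parallel annuli, and the outer two are glued so that the middle one becomes a torus. This is the same as attaching $T^2\times I$ along that neighborhood. Finally $H_1(N_\tau)$ is generated by $x_j,y_j,x_j^*,y_j^*,\lambda$ with the single relation $y_1+y_2=y_1^*+y_2^*$, and $\beta=x_1^*+x_2^*$.
\end{proof}

\section{Knots in handlebodies}

\subsection{Fillings of $N_\tau$}
For $n\geq1$, let $N_\tau(n)$ be obtained from the core of $N_\tau$ by Dehn filling along the four slopes
\begin{equation}\label{slopes}
y_jx_j^{-n},\qquad x_j^*(y_j^*)^{-n}\qquad(j=1,2).
\end{equation}
One boundary torus is left, with basis $\mu,\lambda$.

\begin{lemma}\label{fillings}
\begin{enumerate}
\item[\rm(i)] Filling $N_\tau(n)$ along $\lambda\mu^n$ gives a handlebody.
\item[\rm(ii)] Filling $N_\tau(n)$ along $\mu$ gives a handlebody $V$, in which $\beta$ bounds a disc. The core $K$ of the last filling torus meets some meridian disc of $V$ exactly once.
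\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{block}, the filled cores of $N$ and $N^*$ are handlebodies of genus two, with free bases $x_1,x_2$ and $y_1^*,y_2^*$ respectively. In them
\begin{equation}\label{words}
\mu=x_1x_2,\qquad \gamma=x_1^nx_2^n=y_1^*y_2^*,\qquad \beta=(y_1^*)^n(y_2^*)^n .
\end{equation}
The curve $\gamma$ is primitive in the second handlebody, so their union $V_0$ is a handlebody. It has the free basis $x_1,x_2,y_1^*$, and $\mu$ is primitive in it.

By Proposition \ref{seed}, a filling of $N_\tau(n)$ is obtained by attaching a solid torus to $V_0$ along the annulus of $\mu$. In case (i) this annulus is longitudinal in the solid torus, so the result is homeomorphic to $V_0$.

In case (ii) the annulus is meridional. Cut the solid torus along the two discs bounded by the boundary curves of the annulus. One piece is a 2-handle attached along $\mu$, and the other is a 1-handle whose cocore meets $K$ once. Hence $V$ is a handlebody. In $\pi_1(V)$ we have $x_2=x_1^{-1}$, so (\ref{words}) gives successively $\gamma=1$, $y_2^*=(y_1^*)^{-1}$ and $\beta=1$. By Dehn's lemma $\beta$ bounds a disc.
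\end{proof}

\subsection{Passing to finite volume}
\begin{proposition}\label{handlebody}
Let $\im\tau>4/5$ and $\epsilon>0$. There are a handlebody $H$, a pants decomposition $P$ of $\partial H$, and a knot $K\subset H$ with meridian $\mu$ and a longitude $\lambda$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The pair $(H\setminus N(K),P)$ is hyperbolic, and the shape of $(\mu,\lambda)$ is within $\epsilon$ of $\tau$.
\item[\rm(ii)] Some non-separating curve $\beta$ of $P$ bounds a disc in $H$.
\item[\rm(iii)] Some meridian disc of $H$ meets $K$ exactly once.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $N_\tau=\bh^3/G$. Normalized quasiconformal maps tend to the identity as their dilatation tends to $1$. So Proposition \ref{brooks} gives a conjugate $G'$ with a complete configuration, for which the shape of $(\mu,\lambda)$ is within $\epsilon/2$ of $\tau$.

Remove from $\bh^3/G'$ the open half-spaces spanned by the discs, and double along the resulting totally geodesic faces. The double is complete and geometrically finite. Each cusp of $G'$ appears twice, with unchanged shape, and each tangency point of the configuration gives a new rank one cusp. The conformal boundary consists of the doubles of the interstices, all of which are thrice-punctured spheres. Each of these is the quotient of a round disc, namely the one whose boundary passes through the tangency points of a lift of the interstice. Hence the convex core has finite volume and totally geodesic boundary, and it defines a hyperbolic pair $(X,P)$.

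The manifold $X$ is the union of two copies of the core of $N_\tau$ along finitely many disjoint discs in their genus three boundary components. It therefore has only one boundary component other than tori, and $P$ contains the curve $\beta$ of the first copy. Since $X$ retracts onto that copy, $\beta$ is non-zero in $H_1(X)$ by Proposition \ref{seed}. In particular it is non-separating.

Now fill both copies along the slopes (\ref{slopes}), and fill the last torus of the second copy along $\lambda\mu^n$. All nine slopes tend to infinity with $n$. By (H4), for large $n$ we get a hyperbolic pair with one torus, on which the shape of $(\mu,\lambda)$ is within $\epsilon$ of $\tau$. Let $H$ be obtained by filling this torus along $\mu$, and let $K$ be the core. By Lemma \ref{fillings}, $H$ is a union of two handlebodies along discs, so it is a handlebody. Properties (ii) and (iii) follow from Lemma \ref{fillings}(ii), after isotoping the boundary of the meridian disc off the gluing discs.
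\end{proof}

\section{Cusp shapes of knots and links}

\subsection{Knotting a handle}
\begin{proposition}\label{closing}
Suppose that $(H\setminus N(K),P)$ is a hyperbolic pair satisfying {\rm(ii)} and {\rm(iii)} of Proposition \ref{handlebody}. Let $\lambda$ be any longitude of $K$, and let $\tau'$ be the shape of $(\mu,\lambda)$. Then there are hyperbolic knots $K_n\subset S^3$ with $\tau(K_n)\to\tau'$.
\end{proposition}
\begin{proof}
\emph{The embedding.} Embed $H$ in $S^3$, preserving the orientation. Composing the embedding with a twist of $H$ about the disc in (iii) changes $\lk(\lambda,K)$ by $\pm1$. So we may assume that $\lk(\lambda,K)=0$.

Let $\Delta\subset H$ be a disc bounded by $\beta$ and transverse to $K$, and let $m$ be the algebraic intersection number of $K$ with $\Delta$. Regard a thin neighborhood $\Delta\times[-1,1]$ as a 1-handle with core arc $e_0$, and let $H'$ be the rest of $H$. The surface $\Sigma=\partial H'$ is connected because $\beta$ is non-separating. Write the closure of $S^3\setminus H'$ as $W_1\cup W_2$, where $W_1=\Sigma\times[0,1]$ is a collar of $\Sigma=\Sigma\times\{0\}$ meeting $e_0$ in two vertical arcs. Put
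$$P_0=P\setminus\{\beta\}\subset\Sigma\times\{0\},\qquad P_1=P_0\times\{1\}.$$
Choose a small disc $\Delta'$ in the interior of $W_2$ which meets $e_0$ once, and put $\kappa=\partial\Delta'$.

Apply (H2) to the two arcs $e_0\cap W_1$ in $W_1$, and to the arc $e_0\cap W_2$ in $W_2\setminus N(\kappa)$. The three new arcs form an arc $e$ for which
$$E_1=W_1\setminus N(e),\qquad E_2=W_2\setminus N(e\cup\kappa)$$
satisfy the hypotheses of (H1). Re-embed $H$ by keeping $H'$ fixed and running the 1-handle along $e$.

The arc $e$ is obtained from $e_0$ by isotopies and self-crossing changes outside $H'$. Each crossing change alters $\lk(\lambda,K)$ by $\pm2m^2$, and a full twist of the handle alters it by $\pm m^2$. We twist the handle so that $\lk(\lambda,K)=0$ still holds.

\emph{The hyperbolic link.} Let $L=K\cup\beta\cup\kappa\cup P_0\cup P_1$. The curves of $P_0\cup P_1$ together with meridians of the two arcs $e\cap W_1$ form a pants decomposition of $\partial E_1$. The curves of $P_1$ and a meridian of $e\cap W_2$ do the same for the non-torus boundary of $E_2$. By (H1) these make $E_1$ and $E_2$ hyperbolic pairs.

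The side of the handle is an annulus with core $\beta$, so deleting it has the same effect as deleting $\beta$. Thus $S^3\setminus L$ is obtained by gluing these two pairs and $(H\setminus N(K),P)$ along their pants. By (H3) the link $L$ is hyperbolic. The cusp of $K$ lies entirely in the third piece, so $(\mu,\lambda)$ has shape exactly $\tau'$ in $S^3\setminus L$.

\emph{The surgery.} Slide $\Delta$ to one end of the handle. The discs $\Delta,\Delta'$ and the annuli $p\times[0,1]$, $p\in P_0$, are then pairwise disjoint, and their boundary is $L\setminus K$. Perform an $n$-twist along $\Delta$ and along each annulus, and a $(-n)$-twist along $\Delta'$. By Section \ref{twists} the result is $S^3$, and $K$ becomes a knot $K_n$ with meridian $\mu$. By (H4), $K_n$ is hyperbolic for large $n$, and the shape of $(\mu,\lambda)$ tends to $\tau'$.

\emph{The longitude.} It remains to show that $\lambda$ is the Seifert longitude of $K_n$. We compute in $H_1(S^3\setminus K_n)=\bz$, where $\mu=1$. For a component $J$ of $L\setminus K$, let $\mu_J$ be its meridian and $\lambda_J$ the longitude given by its disc or annulus. Since $\lk(\lambda,K)=0$,
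\begin{equation}\label{longitude}
\lambda=\sum_J\lk(K,J)\,\mu_J .
\end{equation}
The arc $e$ meets $\Delta'$ algebraically once and each annulus algebraically zero times, because the homotopies preserve these numbers. So, with suitable orientations, $K$ meets each of $\Delta,\Delta'$ algebraically $m$ times and each annulus algebraically zero times.

For the discs this gives $\lambda_\beta=\lambda_\kappa=m$. The surgery relations then give $\mu_\beta=-nm$ and $\mu_\kappa=nm$, so these two components contribute $-nm^2+nm^2=0$ to (\ref{longitude}). For the two ends $p,p'$ of an annulus, oriented in parallel, we have $\lambda_p=\lambda_{p'}$ and $\lk(K,p)=\lk(K,p')$. The relations $\mu_p+n\lambda_p=0=\mu_{p'}-n\lambda_{p'}$ give $\mu_p+\mu_{p'}=0$, so their contributions cancel too. Therefore $\lambda=0$.
\end{proof}

\subsection{Density of cusp shapes}
\begin{theorem}\label{main}
The closure of the set $\{\tau(K)\mid K\subset S^3\text{ is a hyperbolic knot}\}$ contains the half-plane $\im\tau\geq4/5$.
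\end{theorem}
\begin{proof}
By Propositions \ref{handlebody} and \ref{closing}, the closure contains points arbitrarily near each $\tau$ with $\im\tau>4/5$.
\end{proof}

\begin{corollary}\label{dense}
The cusp shapes of hyperbolic knots in $S^3$ are dense in the moduli space $\mathcal M$.
\end{corollary}
\begin{proof}
Every point of $\mathcal M$ has a representative with $\im\tau\geq\sqrt3/2>4/5$.
\end{proof}

\begin{remark}
The half-plane in Theorem \ref{main} cannot be replaced by the whole upper half-plane. If the maximal cusp torus of $K$ has area $A$ and meridian length $\ell$, then $\im\tau(K)=A/\ell^2$. Every slope on that torus has length at least $1$, so $A\geq\sqrt3/2$, while $\ell\leq6$ by \cite{Ag,La}. Hence $\im\tau(K)\geq\sqrt3/72$.
\end{remark}

\begin{example}
Taking $\tau=\frac12+\frac45i$, we have $|\tau|=|\tau-1|<1$. So there are infinitely many hyperbolic knots for which both the Seifert longitude and an adjacent integral slope are shorter than the meridian.
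\end{example}

The construction also applies to links and to other ambient manifolds.

\begin{theorem}
\begin{enumerate}
\item[\rm(i)] Let $\im\tau_j\geq4/5$ for $j=1,\dots,r$, and let $\epsilon>0$. There is a hyperbolic link in $S^3$ with $r$ components such that, for every $j$, the meridian and the Seifert longitude of the $j$-th component have shape within $\epsilon$ of $\tau_j$.
\item[\rm(ii)] For every closed connected oriented 3-manifold $Y$, the cusp shapes of hyperbolic knots in $Y$ are dense in $\mathcal M$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) We may assume $\im\tau_j>4/5$. Join $N_{\tau_1},\dots,N_{\tau_r}$ in a row, by removing half-spaces over small disjoint discs of their conformal boundaries and gluing the boundary planes in pairs. The result is geometrically finite, and its core is the boundary connected sum of the cores. Use it in place of $N_\tau$ in the proof of Proposition \ref{handlebody}, applying Lemma \ref{fillings} to each summand. We obtain a link $K^1\cup\dots\cup K^r$ in a handlebody, where each $K^j$ meets once some meridian disc disjoint from the other components.

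Twists about these discs make all the numbers $\lk(\lambda^j,K^j)$ zero. Now follow the proof of Proposition \ref{closing} with the curve $\beta$ of the first summand. Its disc meets only $K^1$, so the linking number computations apply to the other components with $m=0$.

(ii) In the proof of Proposition \ref{closing}, embed $H$ in a ball in $Y$ and let $W_1\cup W_2$ be the closure of $Y\setminus H'$. The twists give back $Y$. The only other use of $S^3$ was to identify the Seifert longitude, and this does not affect the point of $\mathcal M$.
\end{proof}

\appendix
\section{Complete circle configurations}\label{app}
We prove Proposition \ref{brooks} from Brooks' results on four circles.

\subsection{Chains of four discs}
A \emph{chain} is a cyclically ordered set of four round discs in the sphere, in which consecutive discs are externally tangent and opposite discs are disjoint. Its complement consists of two quadrilaterals, which we label inner and outer. Let $p$ and $q$ be the logarithms of their conformal moduli. The chain is \emph{packable} if finitely many discs can be added in the inner quadrilateral so that only triangles remain in it. We use two facts from \cite{Br1}.
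\begin{enumerate}
\item[(B1)] The map $(p,q)$ is a homeomorphism from the space of M\"obius classes of chains to $\mathbb R^2$. This is the Ahlfors--Bers parametrization for the group generated by the four reflections.
\item[(B2)] Packable chains are dense. They include all chains whose inner continued fraction parameter is rational.
\end{enumerate}

Suppose that $Q$ is a quadrilateral interstice of a configuration, and let $\widetilde G$ be generated by $G$ and the reflections in all the circles. Identify a lift of $Q$ conformally with a rectangle, and stretch it affinely so that its modulus is multiplied by $e^t$. Spread the resulting Beltrami coefficient by $\widetilde G$, and extend it by zero. The normalized solution $f_t$ of the Beltrami equation is $e^{|t|}$-quasiconformal and depends continuously on $t$. It conjugates $\widetilde G$ to a M\"obius group and reflections to reflections, so it carries the configuration to a configuration. We call this \emph{stretching} $Q$.

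\begin{lemma}\label{curve}
If the chain $(p_0,q_0)$ is packable, there is a $1$-Lipschitz function $\varphi:\mathbb R\to\mathbb R$ with $\varphi(q_0)=p_0$ such that every chain $(\varphi(q),q)$ is packable.
\end{lemma}
\begin{proof}
Pack the inner quadrilateral and stretch the outer one, with $G$ trivial. This gives a packable chain $(\varphi(q),q)$ for each $q$. The chains for $q$ and $q'$ are related by an $e^{|q-q'|}$-quasiconformal map, so $|\varphi(q)-\varphi(q')|\leq|q-q'|$.
\end{proof}

\subsection{Proof of Proposition \ref{brooks}}
Cut off a punctured monogon at each puncture of $S$. The rest of $S$ is compact. As in \cite{Br2}, add strings of small tangent discs which cut it into simply connected polygons, and subdivide each polygon with five or more sides by inscribed discs, until only triangles and quadrilaterals are left.

We may assume that the four discs around each lifted quadrilateral form a chain. To arrange this, inscribe a disc at the top left corner and enlarge it until it touches the bottom or the right side. If it touches both, only triangles remain. Otherwise there remains a quadrilateral, in which the new disc replaces the left or the top disc and is disjoint from the opposite one. The same side can be replaced only finitely many times in succession, since the discs touching two fixed opposite sides have radii bounded below. So eventually either both sides have been replaced or only triangles remain.

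Let $Q$ be a quadrilateral interstice, with chain $(p,q)$, and let $\delta>0$. Stretching $Q$ changes this chain to $(p+t,\,q+\psi(t))$, where $\psi$ is continuous and $|\psi(t)|\leq|t|$. For $t\neq0$ the inequality is strict. Indeed, by Gr\"otzsch's theorem equality would force $f_t$ to be an affine stretch on the whole outer quadrilateral, whereas $f_t$ is conformal on the lifts of the punctured monogons, which lie there.

By (B2), choose a packable chain $(p_0,q_0)$ with
$$|p_0-p|+|q_0-q|<\delta-\max\{|\psi(\delta)|,|\psi(-\delta)|\},$$
and let $\varphi$ be as in Lemma \ref{curve}. Then $|\varphi(q+\psi(\pm\delta))-p|<\delta$. So the continuous function $p+t-\varphi(q+\psi(t))$ is negative at $t=-\delta$ and positive at $t=\delta$, and it vanishes at some $t$ in between. By (B1), the chain of $f_t(Q)$ is packable for this $t$.

Add the discs of such a packing and all their translates. We have removed one quadrilateral by an $e^{\delta}$-quasiconformal deformation, and the other quadrilaterals are still bounded by chains. Repeating this for each of the finitely many quadrilaterals, with $\delta$ small, proves the proposition. \qed

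\end{document}
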